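\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The GHS Inequality for the Random-Cluster Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the random-cluster model with a real cluster weight $q\ge 1$ on a finite graph with arbitrary edge weights. Each vertex $x$ carries an external field $h_x\ge 0$, represented by an edge to a ghost vertex, and its magnetization $m_x$ is the probability that it is connected to the ghost. The question studied here is whether the magnetization is concave in the field, in the strong sense that $\partial^2 m_x/\partial h_y\partial h_z\le 0$ for all vertices $x,y,z$. For $q=1$ (percolation) this is elementary. For $q=2$ (the Ising model) it is the GHS inequality, proved by Griffiths, Hurst and Sherman in 1970. The proofs for $q=2$ use spins or random currents, and do not apply to the values in between.

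We show that the inequality holds on all graphs if and only if $q\le 2$. The proof rests on a propagation principle: if the joint cumulants of a two-coloring of the clusters are nonnegative up to a given order in zero field, they remain so in every nonnegative field. The same principle gives the exact thresholds for the inequalities of the next two orders, $q=3-\sqrt3$ and $q=6-2\sqrt6$. For $1\le q\le 2$, it follows that truncated correlations decrease with the field and that connection probabilities are submodular in the wired set. In a positive field, it also follows that the influence of the boundary decays at an explicit exponential rate, at all temperatures and on all graphs of bounded degree.
\end{abstract}

\tableofcontents

\section{Introduction}

The random-cluster model interpolates between percolation and the Ising model as its cluster weight $q$ goes from $1$ to $2$. At both ends of this interval, the response to an external field has diminishing returns: the more field there is, the smaller the effect of adding some. For percolation, this is seen from the formula
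\begin{equation}\label{eq:perc}
1-m_x=\E\Big[\exp\Big(-\sum_{y\in C_x}h_y\Big)\Big],
\end{equation}
where $C_x$ is the cluster of $x$ in the graph without the ghost. For the Ising model, it is the GHS inequality, one of the basic tools of the subject. When $1<q<2$, the law of $C_x$ depends on the field, so that \eqref{eq:perc} is lost, and there are no spins to replace it.

Our main result (Theorem \ref{thm:ghs}) is that
\[
\frac{\partial^2 m_x}{\partial h_y\,\partial h_z}\le 0\qquad\text{for all } 1\le q\le 2,
\]
on every finite graph, for all couplings and all nonnegative fields. The range of $q$ is optimal: for $q>2$, the inequality fails on every graph.

To prove it, we color each cluster other than that of the ghost black with probability $1-1/q$. Up to a sign and a constant, the derivatives of the magnetization are the joint cumulants of the colors, and the GHS inequality says that the third cumulants are nonnegative. In zero field, these have the sign of the third cumulant of a Bernoulli variable with mean $1-1/q$. This is where the condition $q\le 2$ comes from.

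The passage to positive fields is made one vertex at a time. A finite field at a vertex lies between no field and an infinite field. The first case has one nonzero field fewer, and the second has one vertex fewer. We show that the cumulant generating function is a convex combination of those of the two extreme cases, plus a power series whose relevant coefficients are nonnegative by the induction hypothesis. This step works for all $q>1$ and at all orders. It uses neither duplicated variables nor a switching lemma, and it also gives a short proof of the original GHS inequality.

We also obtain the following results.
\begin{itemize}
\item The cumulants are nonnegative up to order four on all graphs exactly when $q\le 3-\sqrt 3$, and up to order five exactly when $q\le 6-2\sqrt 6$ (Theorem \ref{thm:higher}).
\item For $1\le q\le 2$, truncated correlations are nonincreasing in the fields, and the probability of being connected to a wired set is a submodular function of this set (Corollary \ref{cor:cons}).
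\item For $1\le q\le 2$, if the couplings at each vertex sum to at most $L$ times its field, the influence of the boundary at distance $r$ is at most $(L/(1+L))^r$. Hence the free and wired measures coincide (Theorem \ref{thm:uniq}).
\end{itemize}

The text is organized as follows. Section \ref{sec:model} introduces the model and its coloring. The cumulants in zero field are computed in Section \ref{sec:zero}. Section \ref{sec:field} contains the propagation principle and the main theorems, and Section \ref{sec:tl} treats infinite graphs. Two routine proofs are deferred to the appendix.

We end with the relevant literature. The random-cluster model was introduced by Fortuin and Kasteleyn \cite{FK}. The standard reference is \cite{Grimmett}, and the model with external fields is studied in \cite{BBCK}. On the complete graph, $q=2$ is known to separate continuous from discontinuous transitions \cite{BGJ}. Inequalities that hold for all $q\ge1$, such as FKG or the recent connection inequality of \cite{JLS}, do not see this threshold. Random colorings of clusters are studied in \cite{Haggstrom}.

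The GHS inequality was proved in \cite{GHS}. Proofs by duplication of variables were given in \cite{Lebowitz,EM}, and the inequality was extended to a class of real-valued spins in \cite{EMN}; see \cite{vEHL} for recent work on this class. It enters the proof of sharpness of the Ising transition in \cite{ABF}, which parallels the use of the ghost field for percolation in \cite{AB}. To the best of our knowledge, it was not known for any non-integer $q$.

Two of our arguments have precedents. An induction on both the number of vertices and the support of a field was used by Ding, Song and Sun \cite{DSS} for a different Ising inequality. It is also used by Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD}, who announce a proof of the GHS inequality for real-valued spins by a maximum principle. In Section \ref{sec:tl}, the idea of deducing uniqueness from concavity is due to Preston \cite{Preston}, and the comparison between a boundary condition and the field on the last layer follows the argument of Dembo and Montanari \cite{DM} for the Ising model on trees.

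\section{The Model}\label{sec:model}

\subsection{The Random-Cluster Measure in a Field}

Fix a real $q\ge 1$. A \emph{system} consists of a finite simple graph $G=(V,E)$, couplings $J_e\in[0,\infty)$ for $e\in E$, and fields $h_x\in[0,\infty)$ for $x\in V$. We put $J_{xy}=0$ if $xy\notin E$, and $h(C)=\sum_{x\in C}h_x$. Induced subgraphs inherit their couplings from $G$.

Add a ghost vertex $\g$ and, for each $x\in V$, an edge $x\g$ with coupling $J_{x\g}=h_x$. Let $p_e=1-e^{-J_e}$. The random-cluster measure on the edge configurations $\omega$ of the enlarged graph is
\[
\phi_h(\omega)=\frac1{Z_G(h)}\,q^{k(\omega)}\prod_e p_e^{\omega_e}(1-p_e)^{1-\omega_e},
\]
where $k(\omega)$ is the number of open clusters that do not contain $\g$. We write $x\con y$ when $x$ and $y$ are joined by an open path, which may go through $\g$. The \emph{magnetization} at $x$ is
\[
m_x(h)=\phi_h(x\con\g),
\]
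and $\partial_y$ stands for $\partial/\partial h_y$.

We use the following classical facts, valid on any finite graph for $q\ge1$ and $p_e\in[0,1]$; see \cite[Chapter 3]{Grimmett}.
\begin{itemize}
\item[(F1)] Increasing events are nonnegatively correlated (the FKG inequality).
\item[(F2)] The measure is stochastically nondecreasing in each $p_e$.
\item[(F3)] Conditioning an edge to be closed, or setting $p_e=0$, amounts to deleting it. Conditioning it to be open, or setting $p_e=1$, amounts to contracting it. Parallel edges may be merged by adding their couplings.
\end{itemize}

\subsection{The Colored Model}

Given $\omega$, color the cluster of $\g$ white. Color the other clusters independently, black with probability
\[
a=1-\frac1q
\]
and white otherwise. Let $\eta_x\in\{0,1\}$ be the indicator that $x$ is black, and let $\mu_h$ be the law of $\eta=(\eta_x)_{x\in V}$.

The next lemma is proved in Appendix \ref{app:rep}.

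\begin{Lem}\label{lem:rep}
The following holds for every system.
\begin{itemize}
\item[(i)] Let $\E_p$ be the expectation for independent percolation on $E$ with parameters $p_e$. Then
\begin{equation}\label{eq:Z}
Z_G(h)=\E_p\Big[\prod_{C}\big(1+(q-1)e^{-h(C)}\big)\Big],
\end{equation}
where the product is over the clusters. We use this formula to define $Z_G$ on all of $\mathbb R^V$.
\item[(ii)] For $t\in\mathbb R^V$, we have $\sum_\eta e^{t\cdot\eta}\mu_h(\eta)=Z_G(h-t)/Z_G(h)$. Moreover, $\mu_h(\eta)$ is proportional to $e^{-h\cdot\eta}\mu_0(\eta)$.
\item[(iii)] For $b\in V$, we have $\mu_h(\eta_b=0)>0$. Under $\mu_h(\,\cdot\mid\eta_b=0)$, the vector $(\eta_y)_{y\ne b}$ is distributed as the coloring of the system on $G-b$ with fields $h_y+J_{by}$.
\end{itemize}
\end{Lem}

\subsection{The Cumulants}

For a law $\nu$ on $\{0,1\}^V$, let $K_\nu(t)=\log\sum_\eta e^{t\cdot\eta}\nu(\eta)$. Its joint cumulants of order $k$ are
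\[
\kappa(x_1,\dots,x_k)=\frac{\partial^k K_\nu}{\partial t_{x_1}\cdots\partial t_{x_k}}(0),
\]
where the vertices $x_i$ need not be distinct.

\begin{Def}
The law $\nu$ is \emph{$N$-positive} if all its joint cumulants of orders $1,\dots,N$ are nonnegative. Equivalently, all Taylor coefficients of $K_\nu$ at $0$ of total degree at most $N$ are nonnegative.
\end{Def}

Let $\kappa_h$ denote the cumulants of $\mu_h$. By Lemma \ref{lem:rep}(ii),
\[
\kappa_h(x_1,\dots,x_k)=(-1)^k\,\partial_{x_1}\cdots\partial_{x_k}\log Z_G(h).
\]
By the definition of the coloring, $\kappa_h(x)=a(1-m_x)$. Hence, for $q>1$ and $k\ge1$,
\begin{equation}\label{eq:dict}
(-1)^{k-1}\,\partial_{y_1}\cdots\partial_{y_k}m_x=\frac1a\,\kappa_h(x,y_1,\dots,y_k).
\end{equation}
For $q=1$, the edges are independent and \eqref{eq:perc} holds, so the left-hand side of \eqref{eq:dict} is nonnegative for every $k\ge 1$.

\begin{Rem}
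For $q=2$, the variables $\sigma_x=1-2\eta_x$ form the Ising model with couplings $J/2$ and fields $h/2$. Their third cumulants are $-8\kappa_h(x,y,z)$, so that $\kappa_h(x,y,z)\ge0$ is the classical GHS inequality.
\end{Rem}

\section{Zero-Field Analysis}\label{sec:zero}

In this section, $q>1$ and $h=0$. The ghost is then isolated.

\subsection{Preliminary Observations}

The cumulants of orders $2$ to $5$ of a Bernoulli variable with mean $a$ are
\begin{equation}\label{eq:c}
c_2=\frac{q-1}{q^2},\qquad c_3=c_2\,\frac{2-q}{q},\qquad c_4=c_2(1-6c_2),\qquad c_5=c_3(1-12c_2).
\end{equation}
Fix vertices $x_1,\dots,x_k$ with $k\le 5$. For $B\subset\{1,\dots,k\}$, let $I_B$ be the indicator that the vertices $x_i$, $i\in B$, all lie in one cluster, and let
\[
M_B=\E\prod_{i\in B}(\eta_{x_i}-a).
\]
Given $\omega$, the variables $\eta_x-a$ are centered, equal within a cluster, and independent across clusters. Their conditional joint cumulant over a set $B$ with $|B|\ge2$ is therefore $c_{|B|}I_B$. Applying the moment--cumulant formula given $\omega$, and then averaging, we get
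\begin{equation}\label{eq:mom}
M_B=\sum_{\pi}\E\prod_{A\in\pi}c_{|A|}I_A,
\end{equation}
where $\pi$ runs over the partitions of $B$ into blocks of size at least two.

\subsection{Relations up to Order Five}

\begin{Lem}\label{lem:zero}
In zero field, $\kappa_0(x_1)=a$ and
\begin{align}
\kappa_0(x_1,x_2)&=c_2\,\E I_{\{1,2\}},\nonumber\\
\kappa_0(x_1,x_2,x_3)&=c_3\,\E I_{\{1,2,3\}},\label{eq:k3}\\
\kappa_0(x_1,\dots,x_4)&=c_4\,\E I_{\{1,\dots,4\}}+c_2^2\sum\Cov(I_A,I_B),\nonumber\\
\kappa_0(x_1,\dots,x_5)&=c_5\,\E I_{\{1,\dots,5\}}+c_2c_3\sum\Cov(I_A,I_B).\nonumber
\end{align}
The first sum is over the three partitions $\{A,B\}$ of $\{1,\dots,4\}$ into two pairs. The second is over the ten partitions of $\{1,\dots,5\}$ into a pair and a triple.
\end{Lem}

\begin{proof}
The cumulants of orders $2$ and $3$ equal the centered moments. Those of orders $k=4,5$ equal $M_{\{1,\dots,k\}}-\sum M_AM_B$, with the sums of the statement. It remains to substitute \eqref{eq:mom}.
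\end{proof}

Let
\[
q_3=2,\qquad q_4=3-\sqrt3\approx1.268,\qquad q_5=6-2\sqrt6\approx1.101.
\]

\begin{Cor}\label{cor:zero}
Let $N\in\{3,4,5\}$. The law $\mu_0$ is $N$-positive for all graphs and all couplings if and only if $q\le q_N$.
\end{Cor}

\begin{proof}
On a single vertex the cumulants are the $c_k$, so the condition $c_3,\dots,c_N\ge0$ is necessary. It is sufficient by Lemma \ref{lem:zero}, since the covariances there are nonnegative by (F1).

By \eqref{eq:c}, $c_3\ge0$ means $q\le2$. In this range, $c_4\ge0$ means $q^2-6q+6\ge0$, that is, $q\le q_4$. In the latter range, $c_5\ge0$ means $q^2-12q+12\ge0$, that is, $q\le q_5$.
\end{proof}

\section{Positive-Field Analysis}\label{sec:field}

\subsection{A Field at One Vertex}

The following lemma is the core of the argument. It applies to an arbitrary law on $\{0,1\}^V$.

\begin{Lem}\label{lem:tilt}
Let $\nu$ be a law on $\{0,1\}^V$, and let $b\in V$ satisfy $\nu(\eta_b=0)>0$. For $s\ge0$, let $\nu_s$ be the law proportional to $e^{-s\eta_b}\nu(\eta)$, and let $\nu_\infty=\nu(\,\cdot\mid\eta_b=0)$. If $\nu$ and $\nu_\infty$ are $N$-positive, then $\nu_s$ is $N$-positive for all $s\ge0$.
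\end{Lem}

\begin{proof}
Write $K$, $K_s$ and $K_\infty$ for the cumulant generating functions of $\nu$, $\nu_s$ and $\nu_\infty$. Let
\[
u(t)=\frac{\partial K}{\partial t_b}(t),\qquad u_0=u(0)<1,\qquad w(t)=\frac{u(t)-u_0}{1-u_0}.
\]
Thus $u(t)$ is the probability of $\{\eta_b=1\}$ under the law proportional to $e^{t\cdot\eta}\nu(\eta)$.

Put $\theta=1-e^{-s}$. Since $\eta_b\in\{0,1\}$, we have $e^{-s\eta_b}=1-\theta\eta_b$. Therefore
\[
K_s(t)=K(t)+\log\frac{1-\theta u(t)}{1-\theta u_0}=K(t)+\log\big(1-\gamma w(t)\big),
\qquad \gamma=\frac{\theta(1-u_0)}{1-\theta u_0}\in[0,1].
\]
The same computation with $\theta=1$ gives $K_\infty=K+\log(1-w)$. As $w(0)=0$, both logarithms can be expanded near $t=0$. The terms linear in $w$ cancel in $\log(1-\gamma w)-\gamma\log(1-w)$, and we obtain
\begin{equation}\label{eq:key}
K_s=(1-\gamma)K+\gamma K_\infty+\sum_{j\ge2}\frac{\gamma-\gamma^j}{j}\,w^j .
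\end{equation}

Consider the Taylor coefficients of total degree at most $N$ on the right-hand side. Those of the first two terms are nonnegative by assumption.

A coefficient of $w$ of degree $\ell\ge1$ is a positive multiple of a cumulant $\kappa(b,x_1,\dots,x_\ell)$ of $\nu$. It is hence nonnegative when $\ell\le N-1$. Since $w$ has no constant term, the coefficients of degree at most $N$ of $w^j$, for $j\ge2$, are sums of products of coefficients of $w$ of degrees between $1$ and $N-1$. They are therefore nonnegative, and they vanish when $j>N$. Finally $\gamma-\gamma^j\ge0$, which concludes the proof.
\end{proof}

\begin{Rem}
At order three, \eqref{eq:key} reads
\begin{align*}
\kappa^{\nu_s}(x,y,z)={}&(1-\gamma)\,\kappa^{\nu}(x,y,z)+\gamma\,\kappa^{\nu_\infty}(x,y,z)\\
&+(\gamma-\gamma^2)(w_{xy}w_z+w_{xz}w_y+w_{yz}w_x)+2(\gamma-\gamma^3)\,w_xw_yw_z,
\end{align*}
with $w_x=\kappa^\nu(b,x)/(1-u_0)$ and $w_{xy}=\kappa^\nu(b,x,y)/(1-u_0)$. Differentiating a third cumulant in $s$ would bring in a fourth cumulant, whose sign is not controlled. The cancellation of the linear term removes this difficulty.
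\end{Rem}

\subsection{The Propagation Principle}

\begin{Prop}\label{prop:prop}
Let $q>1$ and $N\ge1$, and let $G$ be a finite graph with given couplings. Assume that $\mu_0$ is $N$-positive on $G$ and on each of its induced subgraphs. Then $\mu_h$ is $N$-positive on $G$ for all $h\in[0,\infty)^V$.
\end{Prop}

\begin{proof}
We use induction on $|V|$ and, for a given graph, on the number of vertices with a nonzero field. There is nothing to prove if $V$ is empty, and the case $h=0$ is the assumption.

Otherwise, choose $b$ with $h_b>0$. Let $h'$ be obtained from $h$ by replacing $h_b$ with $0$, and let $\nu=\mu_{h'}$. This law is $N$-positive by the inner induction.

By Lemma \ref{lem:rep}(iii), under $\nu_\infty$ the colors off $b$ are those of the system on $G-b$ with the nonnegative fields $h_y+J_{by}$. The graph $G-b$ satisfies the assumption of the proposition, so their law is $N$-positive by the outer induction. The cumulants of $\nu_\infty$ that involve $b$ vanish, because $\eta_b=0$. Hence $\nu_\infty$ is $N$-positive.

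By Lemma \ref{lem:rep}(ii), $\mu_h=\nu_s$ with $s=h_b$. Lemma \ref{lem:tilt} completes the induction.
\end{proof}

\subsection{Main Results}

\begin{Thm}[GHS inequality]\label{thm:ghs}
If $1\le q\le2$, then for every system and all $x,y,z\in V$,
\[
\partial_y m_x\ge0\qquad\text{and}\qquad\partial_y\partial_z m_x\le0 .
\]
If $q>2$, then for every graph, all couplings and every vertex $x$, the magnetization $m_x$ is a strictly convex function of a uniform field in a neighborhood of zero.
\end{Thm}

\begin{proof}
The case $q=1$ follows from \eqref{eq:perc}. For $1<q\le2$, Corollary \ref{cor:zero} and Proposition \ref{prop:prop} show that $\mu_h$ is $3$-positive, and \eqref{eq:dict} gives both inequalities.

For $q>2$, summing \eqref{eq:dict} and \eqref{eq:k3} over $y$ and $z$ gives
\[
\frac{d^2}{ds^2}\,m_x(s\one_V)\Big|_{s=0}=-\frac{c_3}{a}\,\E|C_x|^2=\frac{q-2}{q^2}\,\E|C_x|^2>0,
\]
where $C_x$ is the cluster of $x$ under $\phi_0$.
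\end{proof}

\begin{Thm}\label{thm:higher}
Let $q\ge1$ and $N\in\{4,5\}$. The inequalities
\[
(-1)^{k-1}\,\partial_{y_1}\cdots\partial_{y_k}m_x\ge0,\qquad 1\le k\le N-1,
\]
hold for all systems and all vertices if and only if $q\le q_N$, where $q_4=3-\sqrt3$ and $q_5=6-2\sqrt6$.
\end{Thm}

\begin{proof}
For $q=1$, use \eqref{eq:perc}. For $q>1$, by \eqref{eq:dict}, the inequalities say that $\mu_h$ is $N$-positive. By Proposition \ref{prop:prop}, this holds for all systems if and only if it holds for all systems with $h=0$. Now apply Corollary \ref{cor:zero}.
\end{proof}

\subsection{Monotonicity and Concavity Properties}

For a nonempty $A\subset V$, let $\Theta_x(A)$ be the probability that $x$ is connected to $A$ in the zero-field model in which $A$ is wired, that is, identified to a single vertex. Put $\Theta_x(\emptyset)=0$.

\begin{Cor}\label{cor:cons}
Let $1\le q\le2$.
\begin{itemize}
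\item[(i)] For all $h,v\in[0,\infty)^V$, the function $s\mapsto m_x(h+sv)$ is nondecreasing and concave on $[0,\infty)$.
\item[(ii)] The covariance $\Cov(\eta_x,\eta_y)=a\,\partial_ym_x$ is nonnegative and nonincreasing in each field.
\item[(iii)] For all $A,B\subset V$, $\ \Theta_x(A\cup B)+\Theta_x(A\cap B)\le\Theta_x(A)+\Theta_x(B)$.
\end{itemize}
\end{Cor}

\begin{proof}
Items (i) and (ii) are immediate from Theorem \ref{thm:ghs} and \eqref{eq:dict}. For (iii), fix $H>0$ and let
\[
f(s,t)=m_x\big(H\one_{A\cap B}+s\one_{A\setminus B}+t\one_{B\setminus A}\big).
\]
Its mixed derivative is nonpositive, so $f(H,H)+f(0,0)\le f(H,0)+f(0,H)$. By (F3), $m_x(H\one_S)\to\Theta_x(S)$ as $H\to\infty$, for every $S\subset V$.
\end{proof}

\section{Thermodynamic Limit Analysis}\label{sec:tl}

In this section, $1\le q\le 2$, and $G$ is a locally finite graph, finite or countably infinite. We assume that, for some $L<\infty$,
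\begin{equation}\label{eq:L}
\sum_yJ_{xy}\le L\,h_x\quad\text{for all }x\in V,\qquad\text{and we put}\quad\rho=\frac L{1+L}.
\end{equation}
This holds whenever the degrees and couplings are bounded and the fields are bounded away from zero.

For a finite $\Lambda\subset V$, the \emph{free} measure $\phi^0_\Lambda$ is that of the system induced on $\Lambda$. The \emph{wired} measure $\phi^1_\Lambda$ is obtained from it by replacing $h_x$ with $h_x+\sum_{y\notin\Lambda}J_{xy}$. By (F3), this amounts to identifying $V\setminus\Lambda$ with the ghost. Let $m^0_{x,\Lambda}$ and $m^1_{x,\Lambda}$ be the corresponding magnetizations. By (F2) and (F3), for $x\in\Lambda\subset\Lambda'$,
\begin{equation}\label{eq:sand}
m^0_{x,\Lambda}\le m^0_{x,\Lambda'}\le m^1_{x,\Lambda'}\le m^1_{x,\Lambda}.
\end{equation}
The same ordering holds for increasing events that depend on the edges of $G$ inside $\Lambda$. As $\Lambda\uparrow V$, the two measures therefore converge to measures $\phi^0$ and $\phi^1$ on $\{0,1\}^E$.

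\subsection{Bounds}

Let $B_r(x)$ be the ball of radius $r$ around $x$ for the graph distance $d(\cdot,\cdot)$.

\begin{Lem}\label{lem:bd}
For all $x\in V$ and all integers $r\ge0$, $\ m^1_{x,B_r(x)}-m^0_{x,B_r(x)}\le\rho^{r+1}$.
\end{Lem}

\begin{proof}
Let $f_r=m^0_{x,B_r(x)}$ and $g_r=m^1_{x,B_r(x)}$, with $f_{-1}=0$ and $g_{-1}=1$. Put $\delta_r=g_r-f_r$.

In the system induced on $B_r(x)$, multiply by $s\ge0$ the fields of the vertices at distance exactly $r$ from $x$. Let $\psi(s)$ be the resulting magnetization at $x$. Then $\psi(1)=f_r$, and $\psi(0)\ge f_{r-1}$ by (F2). Only vertices at distance $r$ have neighbors outside the ball, so \eqref{eq:L} and (F2) give $g_r\le\psi(1+L)$.

The function $\psi$ is concave by Corollary \ref{cor:cons}(i). Hence
\[
\delta_r\le\psi(1+L)-\psi(1)\le L\big(\psi(1)-\psi(0)\big)\le L(f_r-f_{r-1})\le L(\delta_{r-1}-\delta_r),
\]
where the last step uses $g_r\le g_{r-1}$. Thus $\delta_r\le\rho\,\delta_{r-1}$, and $\delta_{-1}=1$.
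\end{proof}

\begin{Lem}\label{lem:decay}
If $G$ is finite, then for all $x\in V$ and all integers $r\ge0$,
\[
\sum_{y:\,d(x,y)\ge r}h_y\,\partial_ym_x\le\rho^r .
\]
\end{Lem}

\begin{proof}
Multiply by $s$ the fields at distance at least $r$ from $x$, and let $\psi(s)$ be the resulting magnetization at $x$ in $G$. The sum equals $\psi'(1)$, which is at most $\psi(1)-\psi(0)$ by concavity. In the notation of the previous proof, $\psi(1)\le g_{r-1}$ by \eqref{eq:sand}, and $\psi(0)\ge f_{r-1}$ by (F2). So the sum is at most $\delta_{r-1}\le\rho^r$.
\end{proof}

The next lemma, which holds for all $q\ge1$, is proved in Appendix \ref{app:edge}.

\begin{Lem}\label{lem:edge}
Let $h\le h'$ be two nonnegative fields on the same finite graph, with the same couplings. For every edge $e=xy$ of this graph,
\[
\phi_{h'}(\omega_e=1)-\phi_h(\omega_e=1)\le\big(m_x(h')-m_x(h)\big)+\big(m_y(h')-m_y(h)\big).
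\]
\end{Lem}

\begin{Thm}\label{thm:uniq}
Assume $1\le q\le2$ and \eqref{eq:L}. Let $F\subset E$ be finite, and let the finite set $\Lambda$ contain $B_r(x)$ for every endpoint $x$ of an edge of $F$. Then the total variation distance between the laws of $(\omega_e)_{e\in F}$ under $\phi^0_\Lambda$ and $\phi^1_\Lambda$ is at most $2|F|\rho^{r+1}$. In particular, $\phi^0=\phi^1$.
\end{Thm}

\begin{proof}
By (F2), the two measures have a monotone coupling. The distance is therefore at most
\[
\sum_{e\in F}\big(\phi^1_\Lambda(\omega_e=1)-\phi^0_\Lambda(\omega_e=1)\big).
\]
Each term is at most $2\rho^{r+1}$, by Lemma \ref{lem:edge}, \eqref{eq:sand} and Lemma \ref{lem:bd}. For the last assertion, let $\Lambda\uparrow V$ and then $r\to\infty$.
\end{proof}

\subsection{Phase Diagram on $\mathbb Z^d$}

Take nearest-neighbor couplings equal to $J\ge0$ and a uniform field $h>0$. Then \eqref{eq:L} holds with $\rho=2dJ/(2dJ+h)$. Define
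\[
M(J,h)=\lim_{\Lambda\uparrow\mathbb Z^d}m^0_{0,\Lambda},\qquad
\Gamma_{J,h}(x,y)=\lim_{\Lambda\uparrow\mathbb Z^d}\Cov^0_\Lambda(\eta_x,\eta_y).
\]
The second limit exists because
\[
\E[\eta_x\eta_y]=a^2\,\phi(x\not\con\g,\ y\not\con\g)+a(1-a)\big(\phi(x\con y)-\phi(x\con\g,\ y\con\g)\big),
\]
and each of these probabilities is monotone in $\Lambda$ for $\phi=\phi^0_\Lambda$.

\begin{Cor}
Let $1\le q\le2$ and $d\ge1$.
\begin{itemize}
\item[(i)] The magnetization $M$ is concave in $h>0$. Both $M$ and the edge density $\phi^0(\omega_e=1)$ are jointly continuous on $\{J\ge0,\ h>0\}$.
\item[(ii)] The correlation $\Gamma_{J,h}(x,y)$ is nonnegative and nonincreasing in $h$, and for all integers $r\ge0$,
\[
\sum_{y:\,\|y-x\|_1\ge r}\Gamma_{J,h}(x,y)\le\frac ah\Big(\frac{2dJ}{2dJ+h}\Big)^r .
\]
\end{itemize}
\end{Cor}

\begin{proof}
The sign, monotonicity and concavity statements of Corollary \ref{cor:cons} pass to the limit. By \eqref{eq:sand}, Lemma \ref{lem:bd} and Theorem \ref{thm:uniq}, the magnetization and the edge density are locally uniform limits of continuous functions on $\{J\ge0,\ h>0\}$.

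For the last bound, apply Lemma \ref{lem:decay} to the graph induced on $\Lambda$. This graph satisfies \eqref{eq:L}, and its distance is at least $\|y-x\|_1$. Conclude with Corollary \ref{cor:cons}(ii) and Fatou's lemma.
\end{proof}

\begin{Rem}
Some restriction on $q$ is needed here. For large $q$, the first-order transition of the Potts model persists in small positive fields \cite{BBL}.
\end{Rem}

\section{Conclusion and Future Research}

Among the cluster weights $q\ge1$, the GHS inequality holds exactly for $q\le2$, and the thresholds for the next two orders are explicit. Proposition \ref{prop:prop} reduces the question at any order to the zero-field case. From order six on, the zero-field formulas involve third cumulants of connection events, which the FKG inequality does not control. We do not know whether the single vertex still determines the threshold there. The method also needs a two-valued variable whose conditioning removes a vertex and leaves only fields behind. It therefore does not apply to the XY model, for which we know of no proof of the GHS inequality.

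\section{Appendix}

\subsection{Proof of Lemma \ref{lem:rep}}\label{app:rep}

Fix the states of the edges of $E$, and let $C$ be one of the clusters that they form in $G$. Consider the ghost edges of $C$ and its color.
\begin{itemize}
\item The configurations in which some ghost edge of $C$ is open have total weight $1-e^{-h(C)}$. In this case $C$ is white and does not count in $k(\omega)$.
\item The configuration in which they are all closed has weight $qe^{-h(C)}$, including the cluster factor. The coloring splits it into $(q-1)e^{-h(C)}$ for black and $e^{-h(C)}$ for white.
\end{itemize}
Thus $C$ has weight $1$ when white and $(q-1)e^{-h(C)}$ when black, and these weights multiply over the clusters. Summing over the colors gives \eqref{eq:Z}.

The weight of a coloring $\eta$ depends on $h$ only through the factor $\prod_{C\text{ black}}e^{-h(C)}=e^{-h\cdot\eta}$. This gives (ii).

For (iii), note first that the all-white coloring has total weight $1$, so $\mu_h(\eta_b=0)>0$. The total weight $Z^b_G(h)$ of the colorings with $\eta_b=0$ is given by \eqref{eq:Z} with the factor of the cluster of $b$ replaced by $1$.

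Condition on the percolation configuration in $G-b$. Its clusters $C$ are joined to $b$ independently, with probabilities $1-e^{-J(b,C)}$, where $J(b,C)=\sum_{y\in C}J_{by}$. Each of them contributes the factor
\[
\big(1-e^{-J(b,C)}\big)+e^{-J(b,C)}\big(1+(q-1)e^{-h(C)}\big)=1+(q-1)e^{-h(C)-J(b,C)}.
\]
Hence $Z^b_G(h)=Z_{G-b}\big((h_y+J_{by})_{y\ne b}\big)$ for all real $h$. The moment generating function of $\eta$ given $\eta_b=0$ is $Z^b_G(h-t)/Z^b_G(h)$, and (iii) follows from (ii) applied to $G-b$. \qed

\subsection{Proof of Lemma \ref{lem:edge}}\label{app:edge}

We first check that, for any field,
\begin{equation}\label{eq:edge}
\phi_h(\omega_e=1)=p_e\Big(\frac1q+a\,\phi_h(x\con y)\Big).
\end{equation}
Condition on all edges other than $e$. If they connect $x$ and $y$, both sides equal $p_e$. Otherwise, the events $\{\omega_e=1\}$ and $\{x\con y\}$ coincide and have conditional probability $p'=p_e/(p_e+q(1-p_e))$, which satisfies $p'=p_e(1/q+ap')$.

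Let $W\subset V$ be the set of vertices connected to $\g$. By (F3), given $W$, the configuration on $V\setminus W$ is the zero-field model on the induced graph. Let $\tau(W)$ be the probability that $x\con y$ in this model, with $\tau(W)=0$ if $x$ or $y$ is in $W$. By (F2), $\tau$ is nonincreasing in $W$. Moreover,
\[
\phi_h(x\con y)=\E\big[\one_{\{x,y\in W\}}+\tau(W)\big].
\]
By (F2) again, the sets $W$ and $W'$ for the fields $h$ and $h'$ can be coupled so that $W\subset W'$. Then $\tau(W')\le\tau(W)$ and
\[
\one_{\{x,y\in W'\}}-\one_{\{x,y\in W\}}\le\one_{\{x\in W'\setminus W\}}+\one_{\{y\in W'\setminus W\}}.
\]
Taking expectations, $\phi_{h'}(x\con y)-\phi_h(x\con y)$ is at most the right-hand side in the lemma. Since $0\le ap_e\le1$, \eqref{eq:edge} concludes the proof. \qed

\end{document}
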